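\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\mathbf s}\newcommand{\bq}{\mathbf q}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bp}{\mathbf p}\newcommand{\bj}{\mathbf j}\newcommand{\bK}{\mathbf K}
\newcommand{\av}[1]{\langle #1\rangle}\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\re}{Re}
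\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Critical temperature of disordered superconductors]{The magnetic field dependence of the BCS critical temperature in disordered superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Bardeen--Cooper--Schrieffer functional for lattice fermions in a weak Gaussian random potential and a slowly varying magnetic field. In the diffusive regime we prove that the critical temperature is almost surely given by the formula of Maki and de Gennes, for all fields up to and beyond the one that destroys superconductivity. The field enters only through the lowest eigenvalue of a magnetic Laplacian. We also show that, at every positive temperature, the free energy and the order parameter are described by Usadel's theory in this regime, and by Eilenberger's theory with impurity scattering when the mean free path is comparable to the coherence length.
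\end{abstract}

\maketitle

\section{Introduction}

The theory of superconducting alloys was developed soon after the work of Bardeen, Cooper and Schrieffer (BCS) \cite{BCS}. Anderson \cite{An} and Abrikosov and Gor'kov \cite{AG} found that non-magnetic impurities leave the zero-field critical temperature $T_c$ unchanged. They do change the response to a magnetic field $B$ \cite{G}. For a mean free path much shorter than the coherence length, Maki \cite{M} and de Gennes \cite{dG} obtained the whole transition line,
\begin{equation}\label{MdG}
\ln\frac{T_c}{T}=\digamma\Big(\frac12+\frac{D_0B}{2\pi T}\Big)-\digamma\Big(\frac12\Big)\,.
\end{equation}
Here $\digamma$ is the digamma function and $D_0$ is the diffusion constant of the normal metal. This formula, with its extension by Helfand and Werthamer \cite{HW}, is the standard means of interpreting measurements of upper critical fields. The non-linear theory below the line is due to Eilenberger \cite{E}, Larkin and Ovchinnikov \cite{LO} and Usadel \cite{U}. These derivations average over the impurities by retaining selected diagrams. They also take the order parameter to be smooth and independent of the impurities.

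The mathematical study of BCS theory in external fields began with the derivation of Ginzburg--Landau theory by Frank, Hainzl, Seiringer and Solovej \cite{FHSS1}. In \cite{FHSS2} these authors showed that the leading shift of the critical temperature in weak fields is an eigenvalue of a magnetic Schr\"odinger operator. Fields with non-zero flux were treated in \cite{FHL,DHM1,DHM2}, and general critical points, without fields, in \cite{FHO}. All these works concern clean systems at temperatures in a vanishing neighborhood of $T_c$.

In this paper we remove both restrictions, for a weak on-site attraction on the lattice. The one-particle operator is the Anderson Hamiltonian in a magnetic field. We fix a typical realization of the potential and minimize the non-linear BCS functional over all states. Our first result (Theorem \ref{main}) says that in the diffusive regime
$$
\frac{\underline{T_c(h)}}{T_c}\to t_c(DE_A)\,,\qquad \frac{\overline{T_c(h)}}{T_c}\to t_c(DE_A)\,.
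$$
Here $\underline{T_c(h)}$ and $\overline{T_c(h)}$ are the lower and upper critical temperatures of \cite{FHSS2}, $E_A$ is the lowest eigenvalue of $(-i\nabla+2A)^2$, $D$ is the rescaled diffusion constant, and $t_c$ is the universal function defined by \eqref{MdG}. Thus the eigenvalue that gives the initial shift in \cite{FHSS2} determines, in an alloy, the entire phase boundary. Our second result (Theorem \ref{energy}) derives the theories of Eilenberger and Usadel. To our knowledge, neither these theories nor \eqref{MdG} have been derived rigorously for the Anderson model before.

The probabilistic part of the proof builds on the work of Black, Drogin and Hern\'andez \cite{BDH} on quantum diffusion. From it we take the idea of closing a self-consistent equation by Gaussian concentration and an $\ell^1\to\ell^4$ bound on the resolvent. For the one-particle problem see also \cite{ESY} and the recent preprints \cite{X1,X2}, which we do not use.

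Three further difficulties arise here. The self-energy is a position-dependent matrix, and we have to show that it is smooth. The minimizing order parameter is rough and depends on the disorder, so the resolvent has to be controlled for all bounded order parameters at once (Proposition \ref{rough}). Finally, a discontinuous transition above the line \eqref{MdG} has to be excluded. This is done with a dissipation inequality for Eilenberger's equation that holds at every amplitude (Lemma \ref{diss}).

\section{Description of the model and main results}

Throughout, $d\in\{2,3\}$ and $\cC=(\R/\Z)^d$. The particles move on the lattice $\Lambda=h\Z^d/\Z^d$, where $h^{-1}\in\mathbb N$.

\subsection{The BCS model}

\begin{assumption}\label{ass}
The vector potential $A$ is the sum of a smooth periodic function and a linear function, and the flux through each coordinate two-torus lies in $2\pi\Z$. The chemical potential satisfies $2d-4<|\mu|<2d$. The variables $V_x$, $x\in\Lambda$, are independent standard Gaussians.
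\end{assumption}

We fix magnetic periodic boundary conditions. In other words, $\nabla+iA$ is a connection on a Hermitian line bundle $\mathcal L$ over $\cC$. Wave functions are sections of $\mathcal L$, and order parameters are sections of $\mathcal L^2$. On the latter we put
$$
\Pi=-i\nabla+2A\,,\qquad E_A=\inf\spec\Pi^2\,.
$$
The one-particle Hamiltonian on $\ell^2(\Lambda)$ is
$$
\fh=\fh_0+\lambda V\,,\qquad (\fh_0u)(x)=-\sum_{|y-x|=h}e^{i\int_x^yA}\,u(y)-\mu u(x)\,.
$$
As in \cite{FHSS2}, a state is a matrix $\Gamma=\left(\begin{smallmatrix}\gamma&\alpha\\ \overline\alpha&1-\overline\gamma\end{smallmatrix}\right)$ with $0\le\Gamma\le1$, where the bar denotes complex conjugation of kernels. With a coupling constant $g>0$, its free energy is
$$
\cF_T(\Gamma)=\Tr\fh\gamma+T\Tr\Gamma\ln\Gamma-\frac g2\sum_{x\in\Lambda}|\alpha(x,x)|^2\,.
$$
The normal state $\Gamma_0$ has $\alpha=0$ and $\gamma=(1+e^{\fh/T})^{-1}$. We denote its free energy by $F_T^{(0)}$. The two critical temperatures are the random variables
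\begin{align*}
\overline{T_c(h)}&=\inf\{T>0:\ \Gamma_0\text{ is the only minimizer of }\cF_{T'}\text{ for all }T'>T\}\,,\\
\underline{T_c(h)}&=\sup\{T\ge0:\ \inf\cF_{T'}<F^{(0)}_{T'}\text{ for all }0\le T'<T\}\,.
\end{align*}

Let $\eps(p)=-2\sum_j\cos p_j-\mu$ and $v=\nabla\eps$. By Assumption \ref{ass}, the Fermi surface $\{\eps=0\}$ is connected and has non-vanishing Gauss curvature. Let $\rho_F$ be the total mass of the measure $(2\pi)^{-d}|v|^{-1}d\sigma$ on it, and let $\av\cdot$ be the corresponding average. The critical temperature $T_c$ without disorder and field is defined by
\begin{equation}\label{Tc}
\frac1g=\int_{[-\pi,\pi]^d}\frac{\tanh(\eps(p)/2T_c)}{2\eps(p)}\,\frac{dp}{(2\pi)^d}\,.
\end{equation}
As $T_c\to0$, the right side equals $\rho_F\ln(1/T_c)+\mathrm{const}+o(1)$. Instead of $g$ and $\lambda$ we use the parameters
$$
\xi=\frac h{T_c}\,,\qquad \nu=\frac{\pi\rho_F\lambda^2}{T_c}\,.
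$$
Up to constants, $\xi$ is the clean coherence length in macroscopic units, and $\nu$ is its ratio to the mean free path. We let $h\to0$ in one of two regimes.
\begin{itemize}
\item[(K)] \emph{Kinetic regime.} $\xi>0$ and $\nu\ge0$ are fixed.
\item[(D)] \emph{Diffusive regime.} $\nu\to\infty$, $\nu\le h^{-\kappa}$ and $\xi^2\av{|v|^2}/(2d\nu)\to D\in(0,\infty)$.
\end{itemize}
Here $\kappa>0$ is a small constant, depending only on $d$ and $\mu$, which is fixed in Section \ref{sec:random}. Regime (D) includes $T_c=\lambda^{2+\kappa}$. Almost sure statements hold for any joint realization of the potentials for different $h$.

\subsection{The critical temperature}

For $t>0$ let $\varpi_n=\pi t(2n+1)$, $n\ge0$. For $a\ge0$ let
$$
\mathfrak f(t,a)=\ln t+2\pi t\sum_{n\ge0}\Big(\frac1{\varpi_n}-\frac1{\varpi_n+a/2}\Big)
=\ln t+\digamma\Big(\frac12+\frac a{4\pi t}\Big)-\digamma\Big(\frac12\Big)\,.
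$$
Since $x\digamma'(\frac12+x)<1$, this function is strictly increasing in $t$. As $t\to0$ it tends to $\ln(a/a_c)$, where $a_c=\pi e^{-\gamma_E}$ and $\gamma_E$ is Euler's constant. For $a<a_c$ let $t_c(a)\in(0,1]$ be its zero. For $a\ge a_c$ let $t_c(a)=0$.

\begin{theorem}\label{main}
Under Assumption \ref{ass}, in regime {\rm(D)}, almost surely
$$
\lim_{h\to0}\frac{\underline{T_c(h)}}{T_c}=\lim_{h\to0}\frac{\overline{T_c(h)}}{T_c}=t_c(DE_A)\,.
$$
\end{theorem}

\begin{remarks}
\begin{enumerate}[(1)]
\item A constant field $b$ along an axis has $E_A=2|b|$. In lattice units the field is $B=h^2|b|$ and the diffusion constant is $D_0=\av{|v|^2}/(2\pi d\rho_F\lambda^2)$. Hence $DE_A\sim 2D_0B/T_c$, and we obtain \eqref{MdG}. Since $D$ is arbitrary, the whole curve is covered.
\item Superconductivity is destroyed at $B_{c2}(0)=a_cT_c/(2D_0)$, a field that grows with the disorder. From $t_c(a)=1-\pi a/8+O(a^2)$ one gets the familiar ratio $B_{c2}(0)/(T_c|B_{c2}'(T_c)|)=\pi^2e^{-\gamma_E}/8\approx0.69$. This expansion is the analogue for alloys of the shift found in \cite{FHSS2}. The identity $t_c(0)=1$ is Anderson's theorem.
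\item The sample has a fixed, arbitrary size in units of the coherence length. We do not treat the thermodynamic limit, and we do not obtain a rate of convergence. As in \cite{FHSS2}, the field is external and acts on the orbital motion only.
\end{enumerate}
\end{remarks}

\subsection{Connection to the theories of Eilenberger and Usadel}

We consider fields $\bs=(s_\perp,s_3)$ with values in $\mathcal L^2\oplus\R$. Locally this space is $\C\times\R=\R^3$, with its scalar and vector products. From now on $\nabla$ acts as $\nabla+2iA$ on sections of $\mathcal L^2$, and $\nabla_v=v\cdot\nabla$.

Let $\bs$ be bounded and Borel with $\inf s_3>0$. For $v$ on the Fermi surface, let $n_v$ be the solution of
\begin{equation}\label{ric}
\tfrac\xi2\nabla_vn=\bs-(\bs\cdot n)\,n\,,\qquad |n|=1\,,\qquad\inf n_3>0\,.
\end{equation}
Given a bounded order parameter $\psi$ and $\varpi>0$, \emph{Eilenberger's equation} with impurity scattering is
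\begin{equation}\label{eil}
\bs=(\psi,\varpi)+\nu\,\bQ[\bs]\,,\qquad \bQ[\bs]=\Big\langle\frac{n_v+n_{-v}}{1+n_v\cdot n_{-v}}\Big\rangle\,.
\end{equation}
This is the Riccati form \cite{SM} of the equation, written on the sphere. It has a unique solution $\bs$, and we put $\bq[\psi]=\bQ[\bs]$. In regime (K) we define $f_\varpi[\psi]=q_\perp[\psi]$.

In regime (D) we define instead $f_\varpi[\psi]=N_\perp$, where $N$ is the unique minimizer, among unit fields in $H^1$, of \emph{Usadel's functional}
$$
\mathcal U_{\varpi,\psi}(N)=\int_\cC\Big(\frac D4|\nabla N|^2+\varpi(1-N_3)-\re\overline\psi N_\perp\Big)dX\,.
$$
The existence and uniqueness claims are proved in Section \ref{sec:qc}. In both regimes the macroscopic free energy is
\begin{gather*}
\cE_t(\psi)=\|\psi\|^2\ln t+2\pi t\sum_{n\ge0}\Theta_{\varpi_n}(\psi)\,,\\
\Theta_\varpi(\psi)=\frac{\|\psi\|^2}\varpi-2\re\int_0^1(\psi,f_\varpi[s\psi])\,ds\,.
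\end{gather*}
We shall see that $\Theta_\varpi\ge0$, so the sum is well defined. In regime (D) one has $\Theta_\varpi(\psi)=\|\psi\|^2/\varpi+2\min\mathcal U_{\varpi,\psi}$.

\begin{theorem}\label{energy}
Under Assumption \ref{ass}, in either regime, the following holds almost surely. For every $t>0$ and $T=tT_c$,
$$
\lim_{h\to0}\frac{2h^d}{\rho_FT_c^2}\Big(\inf\cF_T-F_T^{(0)}\Big)=\min_{\psi\in L^\infty}\cE_t(\psi)\,.
$$
The order parameters $\psi_h(x)=-g\alpha(x,x)/T_c$ of minimizing states are bounded in $L^\infty$ and precompact in $L^2$. All their limit points minimize $\cE_t$.
\end{theorem}

In regime (K), the linearization of \eqref{eil} is the operator of Helfand and Werthamer, see \eqref{lin}. We do not decide whether the transition of $\cE_t$ is always continuous in that regime.

\subsubsection*{Notation}
Constants $C,c>0$ are independent of $h$ and of the disorder, and $a\lesssim b$ means $a\le Cb$. The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\cC)$. For functions of $v$ they include the average $\av\cdot$, and for operators $\|\cdot\|$ is the operator norm. A section on $\Lambda$ is extended to $\cC$ by radial parallel transport in the cube of side $h$ around each site. The $\ell^p$ norms carry no factors of $h$. We write $\tau_3=\mathrm{diag}(1,-1)$ and
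$$
[\bs]=\begin{pmatrix}s_3&is_\perp\\ i\overline{s_\perp}&s_3\end{pmatrix},
$$
a matrix of norm $|\bs|$.

\section{Preliminaries}

\subsection{Standard tools}\label{sec:tools}
We use the following facts.
\begin{enumerate}[(T1)]
\item For Hermitian $m\times m$ matrices $B_x$, the probability that $\|\sum V_xB_x\|\ge s$ is at most $2m\exp(-s^2/(2\|\sum B_x^2\|))$ \cite{Tr}.
\item A real $L$-Lipschitz function of $V$ deviates from its mean by more than $s$ with probability at most $2\exp(-s^2/(2L^2))$.
\item There is an $E_0>0$ such that, uniformly for $|E|\le E_0$, the function $\check a(y)=\int_{\eps=E}e^{ip\cdot y}a\,d\sigma$ satisfies $|\check a(y)|\lesssim|y|^{-1/2}\|a\|_{C^1}$ and $\|\check a\|_{\ell^6(\Z^d)}\lesssim\|a\|_{L^2}$. These are the van der Corput and Stein--Tomas estimates \cite[Ch.~VIII, IX]{St}. (The $\ell^6$ norm of a band-limited function is bounded by its $L^6$ norm.)
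\item $\|\av u\|_{H^{1/2}}\lesssim\|u\|+\|\nabla_vu\|$. This is the averaging lemma of \cite{GLPS}. Its hypothesis, $\av{1_{|v\cdot k|\le s}}\lesssim s$ for unit vectors $k$, follows from the curvature of the Fermi surface.
\end{enumerate}

\subsection{Key identity}
For an order parameter $\Delta$ on $\Lambda$ and $\omega>0$ let
$$
H_\Delta=\begin{pmatrix}\fh&\Delta\\ \overline\Delta&-\overline\fh\end{pmatrix},\qquad
\cG=\cG_\Delta=(\omega+iH_\Delta)^{-1},\qquad G=(\omega+i\fh)^{-1}.
$$
With $U=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ we have $U\overline\cG U^*=\cG$. The diagonal blocks therefore have the form
\begin{equation}\label{block}
\cG(x,x)=\begin{pmatrix}a(x)&-iF(x)\\-i\overline{F(x)}&\overline{a(x)}\end{pmatrix},\qquad\re a\ge0\,.
\end{equation}
We shall use repeatedly that $\|G\delta_x\|_{\ell^2}^2=\|G^*\delta_x\|_{\ell^2}^2=\re G(x,x)/\omega$. The resolvent identity gives $F(x)=(G\Delta\cG_{22})(x,x)$ and $\cG_{22}=\overline G-\overline G\,\overline\Delta G\Delta\cG_{22}$. Hence, for $\omega\ge2\|\Delta\|_\infty$,
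\begin{equation}\label{cubic}
|F(x)-(G\Delta\overline G)(x,x)|\le\frac{2\|\Delta\|_\infty^3}{\omega^3}\re G(x,x)\,.
\end{equation}

Let $\omega_n=\pi T(2n+1)$ and
\begin{align*}
\mathcal P_T(\Delta)&=\frac1g\|\Delta\|_{\ell^2}^2-T\Tr\Big[\ln\cosh\frac{H_\Delta}{2T}-\ln\cosh\frac{H_0}{2T}\Big]\\
&=\frac1g\|\Delta\|_{\ell^2}^2-2T\sum_{n\ge0}\ln\big|\det(1+G\Delta\overline G\,\overline\Delta)\big|_{\omega=\omega_n}\,.
\end{align*}
The second line follows from the product formula for $\cosh$. At $T=0$ we take the limit of the first line. For every state,
$$
2\cF_T(\Gamma)=\Tr\fh+\min_\Delta\Big\{\frac1g\|\Delta\|^2_{\ell^2}+\Tr\big[H_\Delta\Gamma+T\Gamma\ln\Gamma+T(1-\Gamma)\ln(1-\Gamma)\big]\Big\},
$$
and the minimum is attained at $\Delta(x)=-g\alpha(x,x)$. Exchanging the two minimizations and using the Gibbs principle, we obtain
$$
2\big(\inf\cF_T-F_T^{(0)}\big)=\min\mathcal P_T\,.
$$
Moreover, the minimizers correspond to each other through $\Delta(x)=-g\alpha(x,x)$ and $\Gamma=(1+e^{H_\Delta/T})^{-1}$. The derivative of the logarithm of the determinant in a direction $\phi$ is $2\re\sum_x\overline\phi F$. A minimizer therefore satisfies the gap equation
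\begin{equation}\label{gap}
\Delta(x)=2gT\sum_{n\ge0}F(x)\big|_{\omega=\omega_n}\,.
\end{equation}

We rescale by $\Delta=T_c\psi$, $T=T_ct$ and $\omega=T_c\varpi$, and set
\begin{gather*}
f^h_\varpi[\psi]=\frac F{\pi\rho_F}\,,\qquad w_\varpi(x)=\frac{\re G(x,x)}{\pi\rho_F\varpi}\,,\qquad
W_t(x)=\frac1{\rho_F}\Big(\frac1g-\frac{\tanh(\fh/2T)}{2\fh}(x,x)\Big),\\
\Theta^h_\varpi(\psi)=(\psi,w_\varpi\psi)-2\re\int_0^1(\psi,f^h_\varpi[s\psi])\,ds\,.
\end{gather*}

\begin{lemma}\label{key}
For $t>0$,
\begin{equation}\label{P}
P_{h,t}(\psi):=\frac{h^d}{\rho_FT_c^2}\mathcal P_T(T_c\psi)=(\psi,W_t\psi)+2\pi t\sum_{n\ge0}\Theta^h_{\varpi_n}(\psi)\,.
\end{equation}
Moreover, $\Theta^h_\varpi\ge0$, and $W_t$ is increasing in $t$.
\end{lemma}

\begin{proof}
Integrate the derivative of the logarithm along $s\Delta$, and use $2T\sum_n(\omega_n^2+E^2)^{-1}=\tanh(E/2T)/(2E)$. This gives \eqref{P}. By the Cauchy--Binet formula, $|\det(1+XY)|^2\le\det(1+XX^*)\det(1+Y^*Y)$. With $X=G\Delta$ and $Y=\overline G\,\overline\Delta$, the logarithm is thus at most $\sum_x|\Delta(x)|^2\re G(x,x)/\omega$. This says that $\Theta^h_\varpi\ge0$. The monotonicity is clear.
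\end{proof}

\section{The quasi-classical equations}\label{sec:qc}

This section is deterministic.

\subsection{Existence and stability}
Along a line $y\mapsto X+y\xi v$ we use a parallel gauge and consider
$$
\cD=[\bs]+\tau_3\partial_y\qquad\text{on }L^2(\R;\C^2)\,.
$$
Its real part is $s_3$, so it is invertible. Let $\mathsf g_v(X)$ be the sum of the two one-sided limits of the kernel of $\cD^{-1}$ at $(0,0)$. We put
$$
\mathsf d(\bs,\bs')=\sup_\cC\frac{|\bs-\bs'|}{\sqrt{s_3s_3'}}\,.
$$
The use of this quantity is familiar from the Dyson equation of random matrix theory \cite{HRS,AEK}.

\begin{lemma}\label{line}
Let $\bs$ be bounded, with $\inf s_3>0$ and $s_3\ge\theta|\bs|$, $\theta>0$. Then \eqref{ric} has a unique solution, and $n_3\ge\theta$. The field $\bQ=\bQ[\bs]$ satisfies $1\le|\bQ|/\theta\le\theta^{-2}$, $Q_3\ge\theta|\bQ|$ and $Q_3\ge\theta$. Moreover, $\av{\mathsf g_v}=\tau_3[\bQ]\tau_3$. For a second such field $\bs'$,
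\begin{equation}\label{contr}
|\bQ-\bQ'|\le\sqrt{Q_3Q_3'}\;\mathsf d(\bs,\bs')\,.
\end{equation}
\end{lemma}

\begin{proof}
On the line, \eqref{ric} reads $\dot n=2(\bs-(\bs\cdot n)n)$. The cap $\{n_3\ge\theta\}$ is forward invariant, since $\dot n_3\ge2|\bs|(\theta-n_3)$ for $n_3\ge0$. The coordinate $z=n_\perp/(1+n_3)$ obeys $\dot z=s_\perp-2s_3z-\overline{s_\perp}z^2$. This flow contracts the Poincar\'e metric $|dz|/(1-|z|^2)$ at the rate $2s_3(1+|z|^2)/(1-|z|^2)\ge2s_3$. Starting in the cap at $y\to-\infty$ therefore gives a solution, and it is the only one with $\inf n_3>0$.

With $\bp=(n_v+n_{-v})/2$ we have $\bQ=\av{\bp/|\bp|^2}$ and $\theta\le p_3\le|\bp|\le1$. The bounds on $\bQ$ follow.

The matrices $\hat s=\tau_3[\bs]$ are Hermitian and satisfy $\hat s\hat n+\hat n\hat s=2\bs\cdot n$. The equation $\cD u=0$ means $\dot u=-\hat su$. Write $uu^*/|u|^2=\frac12(1-\hat n)$. Then $n$ solves the equation above, and $(\ln|u|)\dot{}=\bs\cdot n$. Since
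\begin{equation}\label{logn}
\tfrac12(\ln n_3)\dot{}=s_3/n_3-\bs\cdot n\,,
\end{equation}
the solution $u_-$ belonging to $n_v$ decays exponentially at $-\infty$. In the same way, the solution $u_+$ in the range of $\frac12(1+\hat n_{-v})$ decays exponentially at $+\infty$. The kernel of $\cD^{-1}$ jumps by $\tau_3$ on the diagonal. Hence $\mathsf g_v\tau_3=2P-1$, where
$$
P=\frac{(1+\hat n_{-v})(1+\hat n_v)}{2(1+n_v\cdot n_{-v})}
$$
is the projection onto $u_+$ along $u_-$. The commutator of $\hat n_v$ and $\hat n_{-v}$ is odd in $v$, so $\av{\mathsf g_v}\tau_3=\hat Q$, as claimed.

Finally, the resolvent identity gives
\begin{equation}\label{gg}
\mathsf g_v-\mathsf g_v'=2\int\cD^{-1}(0,y)\,[\bs'-\bs](y)\,\cD'^{-1}(y,0)\,dy\,.
\end{equation}
We also have $\re\cD^{-1}=\cD^{-1}s_3(\cD^{-1})^*=(\cD^{-1})^*s_3\cD^{-1}$ and $\av{\re\mathsf g_v}=Q_3$. So \eqref{contr} follows from the Schwarz inequality in $y$ and $v$.
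\end{proof}

Let $\mathcal T\bs$ denote the right side of the first equation in \eqref{eil}. If $\bs$ and $\bs'$ both lie in the cone $s_3\ge\theta|\bs|$, then \eqref{contr} gives
\begin{equation}\label{contr2}
\mathsf d(\mathcal T\bs,\mathcal T\bs')\le\frac\nu{\nu+\theta\varpi}\,\mathsf d(\bs,\bs')\,.
\end{equation}
In particular, \eqref{eil} has at most one solution. For the rest of this section let
$$
\theta=(1+\|\psi\|_\infty^2/\varpi^2)^{-1/2}.
$$
The iterates of $\mathcal T$ starting from $(\psi,\varpi)$ stay in this cone, are bounded, and have $s_3\ge\varpi$. They converge geometrically to a solution.

By \eqref{gg} and the exponential decay of the kernels, each iterate is $L^2$-continuous in $(\psi,\varpi)$ when $\psi$ ranges over a bounded subset of $L^\infty$ and $\xi,\nu$ are fixed. The convergence of the iterates is uniform on such sets, so $\bq[\psi]$ has the same continuity.

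If $k=\|\psi\|_\infty/\varpi\le1$, then $|n_\perp|\le k$, $q_\perp=\av{n_\perp}+O(k^3)$ and $\bs\cdot n=(\varpi+\nu)(1+O(k^2))$. Hence
$$
(\varpi+\nu+\tfrac\xi2\nabla_v)n_\perp=\psi+\nu\av{n_\perp}+O((\varpi+\nu)k^3)\,.
$$
The operator $S=\av{(\varpi+\nu+\frac\xi2\nabla_v)^{-1}}$ has norm at most $(\varpi+\nu)^{-1}$ on $L^\infty$. We conclude that
\begin{equation}\label{lin}
\|q_\perp[\psi]-(1-\nu S)^{-1}S\psi\|_\infty\lesssim(1+\nu/\varpi)\,k^3\,.
\end{equation}

\subsection{A dissipation inequality}

\begin{lemma}\label{diss}
For every bounded $\psi$, the solution of \eqref{ric} and \eqref{eil} satisfies
\begin{gather*}
\|n_\perp\|\le\frac{\|\psi\|}\varpi\,,\qquad\|q_\perp\|\le\frac{\|\psi\|}{\theta^2\varpi}\,,\\
(\varpi+\nu)\|n-\av n\|^2\le\frac{2\|\psi\|^2}\varpi\,.
\end{gather*}
\end{lemma}

\begin{proof}
The left side of \eqref{logn} is $\frac\xi2\nabla_v\ln n_3$, which has integral zero over $\cC$. Therefore
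$$
\varpi\int\Big\langle\frac{|n_\perp|^2}{n_3}\Big\rangle+\nu\int\Big(q_3\av{1/n_3}-\bq\cdot\av n\Big)=\re(\psi,\av{n_\perp})\,.
$$
We claim that the second integrand is at least $\frac12(1-|\av n|^2)=\frac12\av{|n-\av n|^2}$.

Let $\tilde\bp$ be an independent copy of $\bp$, and put $r=|\bp|$, $\tilde r=|\tilde\bp|$ and $x=\bp\cdot\tilde\bp$. We have $\av n=\av\bp$ and, by convexity, $\av{1/n_3}\ge\av{1/p_3}$. Now symmetrize in $\bp$ and $\tilde\bp$, and use the inequality between the arithmetic and geometric means. The integrand is then bounded below by the mean of
$$
\frac1{r\tilde r}-\frac x2\Big(\frac1{r^2}+\frac1{\tilde r^2}\Big)\,.
$$
Subtract $\frac12(1-x)$. The difference is decreasing in $x$, and $x\le r\tilde r$. At $x=r\tilde r$ it is non-negative, because $2-r^2-\tilde r^2\ge1-r^2\tilde r^2\ge1-r\tilde r$. Since $x$ has mean $|\av n|^2$, the claim follows.

We have shown that $\varpi\|n_\perp\|^2+\frac\nu2\|n-\av n\|^2\le\|\psi\|\|n_\perp\|$. It remains to note that $\|n-\av n\|^2\le2\|n_\perp\|^2$ and $|\bp|\ge\theta$.
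\end{proof}

The current $\bj=(n_v\times n_{-v})/(1+n_v\cdot n_{-v})$ satisfies two exact identities,
\begin{equation}\label{cur}
\tfrac\xi2\av{\nabla_v\bj}=(\psi,\varpi)\times\bq\,,\qquad(\bs\cdot\bp)\,|\bp|^2\,\bj=\tfrac\xi2\,\bp\times\nabla_v\bp\,.
\end{equation}
For the first, differentiating with \eqref{ric} gives $\frac\xi2\nabla_v\bj=\bs\times\bp/|\bp|^2$, and we use $\bq\times\bq=0$. For the second, put $\mathbf b=(n_v-n_{-v})/2$. Then $\bj=-\bp\times\mathbf b/|\bp|^2$ and $\frac\xi2\nabla_v\bp=-(\bs\cdot\bp)\mathbf b-(\bs\cdot\mathbf b)\bp$.

In both regimes $\xi^2$ is comparable to $1+\nu$. For $\varpi\ge\max\{1,\|\psi\|_\infty\}$, Lemma \ref{diss} thus gives $\xi\|\bj\|\lesssim\varpi^{-1/2}\|\psi\|$. The first component of the first identity reads $\frac\xi2\av{\nabla_vj_\perp}=i(\varpi q_\perp-q_3\psi)$. We test it with a smooth $\psi$ and use $q_3\ge\theta$. This gives, for such $\varpi$,
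\begin{equation}\label{tailE}
\frac{\|\psi\|^2}\varpi-\re(\psi,q_\perp[\psi])\lesssim\frac{\|\psi\|\|\nabla\psi\|}{\varpi^{3/2}}+\frac{\|\psi\|_\infty^4}{\varpi^3}\,.
\end{equation}

\subsection{Compactness and the diffusive limit}

\begin{proposition}\label{limit}
Let $h\to0$ in either regime and let $\varpi_h\to\varpi>0$. Let $\psi_h$ be bounded in $L^\infty$ and let $\sigma_h$ be a bounded positive sequence with $\|\psi_h\|\le\sigma_h$. Write $q_\perp=q_\perp[\psi_h]$ for the solution at frequency $\varpi_h$.
\begin{enumerate}[\rm(a)]
\item The sequence $q_\perp/\sigma_h$ is precompact in $L^2$.
\item If $\psi_h\to\psi$ in $L^2$, then $q_\perp\to f_\varpi[\psi]$ in $L^2$.
\item In regime {\rm(D)}, $\limsup\|q_\perp\|/\sigma_h\le(\varpi+DE_A/2)^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Here $\theta$ is bounded away from zero. Since $1-|\bp|^2=|n_v-n_{-v}|^2/4$, Lemma \ref{diss} gives
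\begin{equation}\label{bds}
\|n_\perp\|\lesssim\sigma_h\,,\qquad\|\bq-n\|+\|\bj\|\lesssim\|n-\av n\|\lesssim\sigma_h(1+\nu)^{-1/2}.
\end{equation}
The right side of \eqref{ric} is the component of $(\psi_h,\varpi_h)+\nu(\bq-n)$ orthogonal to $n$. Its norm is $\lesssim\sigma_h(1+\nu)^{1/2}$, so $\|\nabla_vn\|\lesssim\sigma_h$. Now (T4), applied to $p_\perp/|\bp|^2$, proves (a). In regime (K), (b) is the continuity shown above.

Consider regime (D). Along a subsequence, $\sigma_h\to\sigma\ge0$, $\psi_h/\sigma_h\rightharpoonup\phi$ and $q_\perp/\sigma_h\to z$ in $L^2$. By \eqref{bds}, also $p_\perp/\sigma_h\to z$. The fields $n$, $\bp$ and $\bq$ converge boundedly and in measure to
$$
N=\big(\sigma z,\sqrt{1-\sigma^2|z|^2}\big)\,,\qquad\inf N_3>0\,.
$$
The bound on $\nabla_vn$ shows that $z,N\in H^1$, and that $\nabla_vp_\perp/\sigma_h$ and $\nabla_vp_3$ converge weakly to $\nabla_vz$ and $\nabla_vN_3$.

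Multiply the second identity in \eqref{cur} by $\xi/(\nu\sigma_h)$. The current $\xi\bj/\sigma_h$ is bounded in $L^2$, and $\nu^{-1}(\bs\cdot\bp)|\bp|^2\to1$ boundedly and in measure. Also $\av{v_iv_j}=\delta_{ij}\av{|v|^2}/d$. Hence
$$
\frac{\xi}{2\sigma_h}\av{v\,j_\perp}\rightharpoonup\frac{iD}2\,(N_3\nabla z-z\nabla N_3)\,.
$$
The first identity in \eqref{cur} now becomes
$$
\tfrac D2\,\nabla\cdot(N_3\nabla z-z\nabla N_3)=\varpi z-N_3\phi\,.
$$
We test this equation with $z/N_3$. This function is in $H^1$, since either $N_3=1$ or $z$ is bounded. The result is
$$
\int\Big(\frac D2N_3^2\,|\nabla(z/N_3)|^2+\varpi\frac{|z|^2}{N_3}\Big)=\re(z,\phi)\le\|z\|\,.
$$
Since $\nabla N_3\cdot\nabla|z|^2\le0$, we have $N_3^2|\nabla(z/N_3)|^2\ge|\nabla z|^2$. The left side is thus at least $(\varpi+DE_A/2)\|z\|^2$, which proves (c).

For (b), take $\sigma_h$ constant and pass to the limit in all three components. This gives $\frac D2\nabla\cdot(N\times\nabla N)=(\psi,\varpi)\times N$. Testing with $N\times w$, where $w\in H^1\cap L^\infty$, we find
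$$
-\tfrac D2\nabla^2N+\zeta N=(\psi,\varpi)\,,\qquad\zeta=(\psi,\varpi)\cdot N-\tfrac D2|\nabla N|^2\in L^1.
$$
We conclude by a known argument for maps into a hemisphere, compare \cite{INSZ}. If $N+w$ is another unit field, then $2N\cdot w=-|w|^2$, and so
$$
\mathcal U_{\varpi,\psi}(N+w)-\mathcal U_{\varpi,\psi}(N)=\frac12\int\Big(\frac D2|\nabla w|^2+\zeta|w|^2\Big)\ge\frac\varpi2\|w\|^2 .
$$
The inequality follows by testing the third component of the equation with $|w|^2/N_3$, since $\nabla N_3\cdot\nabla(|w|^2/N_3)\le|\nabla w|^2$. Hence $N$ is the unique minimizer, and the whole sequence converges.
\end{proof}

The concave function $s\mapsto\min\mathcal U_{\varpi,s\psi}$ has derivative $-\re(\psi,f_\varpi[s\psi])$. This proves the formula for $\Theta_\varpi$ in regime (D) that was stated before Theorem \ref{energy}. For later use we note that a unit field with $N_\perp=z$, $N_3\ge0$ and $\|z\|_\infty\le\frac12$ satisfies
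\begin{equation}\label{trial}
2\,\mathcal U_{\varpi,\psi}(N)\le(1+2\|z\|_\infty^2)\,\big(z,(\varpi+\tfrac D2\Pi^2)z\big)-2\re(\psi,z)\,.
\end{equation}
Without the factor $1+2\|z\|^2_\infty$, the reverse inequality holds for all unit fields.

\section{The random resolvent}\label{sec:random}

Let $M=h^{-\kappa}$ and $\eta=M^4h$. In both regimes $h/M\le T_c\lesssim h$ and $\lambda^2\lesssim Mh$ for small $h$. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le M^Cb$ for small $h$, with an exponent $C$ that is \emph{independent of $\kappa$}. Only finitely many such exponents occur. We choose $\kappa$ so small that each of the factors $M^C$ is at most $h^{-1/100}$. By \emph{low frequencies} we mean $T_c/M\le\omega\le\eta$.

\subsection{A priori estimates}
Let $K=(\fh_0^2+\eta^2)^{1/2}$ and $\bK=K\oplus\overline K$. Fix finitely many smooth real functions $\chi_j$ with $\sum\chi_j^4=1$. Each is supported in a small ball, over which we trivialize $\mathcal L$.

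Fix also a smooth, compactly supported function $0\le\varphi\le1$ that equals $1$ on the unit ball. Let $\varphi_R$ be the convolution kernel on $\R^d$ of the Fourier multiplier $\varphi(\cdot/R)$. Here $R=M^{C_1}$, and $C_1$ is chosen in \eqref{high}. We smooth a section $\psi$ on $\Lambda$ by
$$
J\psi(X)=\sum_j\chi_j^2(X)\,h^d\sum_y\varphi_R(X-y)\,\chi_j^2(y)\,\psi(y)\,,\qquad X\in\cC\,.
$$
By Plancherel's theorem and direct estimation,
\begin{equation}\label{J}
\|J\psi\|\le\|\psi\|\,,\qquad\|J\psi\|_{C^k}\lesssim R^k\min\{\|\psi\|_\infty,R^{d/2}\|\psi\|\}\,.
\end{equation}
If $\psi_h\to\psi$ in $L^2$, then $J\psi_h\to\psi$. This is clear for restrictions of a smooth section, and follows in general from the first bound.

\begin{lemma}\label{free}
There is a $c>0$, depending only on $d$ and $\mu$, such that
\begin{gather*}
\|K^{-1/2}\|^2_{\ell^2\to\ell^\infty}\lesssim\ln(1/h)\,,\qquad\|K^{-1/2}\|_{\ell^2\to\ell^4}\prec h^{-1/8},\\
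\|K^{-1/2}\psi\overline K^{-1/2}\|_\HS\lesssim\eta^{-1/2}\|\psi\|_{\ell^2}\,,\\
\|K^{-1/2}(\psi-J\psi)\overline K^{-1/2}\|_\HS\lesssim\eta^{-1/2}(M^4/R)^c\ln(1/h)\,\|\psi\|_{\ell^2}\,.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\eps$ and $K_*=(\eps^2+\eta^2)^{1/2}$ act as Fourier multipliers on the infinite lattice. In the local gauge, $\|\eps\chi_j-\chi_j\fh_0\|\lesssim h$. Hence $K_*\chi_jK^{-1}$ is uniformly bounded, and by interpolation so is $K_*^{1/2}\chi_jK^{-1/2}$. The same holds for $\overline K$. It therefore suffices to prove the estimates for $K_*$.

We have $\int K_*^{-1}dp\lesssim\ln(1/h)$, which is the first bound. By (T3), the coarea formula and the Schwarz inequality in the energy, $\|K_*^{-1/2}\|^2_{\ell^2\to\ell^6}\lesssim\ln(1/h)$. Interpolation with $\|K_*^{-1/2}\|\le\eta^{-1/2}$ gives the second bound.

Next, up to normalization,
$$
\|K_*^{-1/2}uK_*^{-1/2}\|_\HS^2=\int|\hat u(k)|^2I(k)\,dk\,,\qquad I(k)=\int\frac{dp}{K_*(p)K_*(p-k)}\lesssim\frac1\eta\,.
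$$
This gives the third bound. On the lattice, $\psi-J\psi=\sum\chi_j^2u_j$, where $\|u_j\|_{\ell^2}\le\|\psi\|_{\ell^2}$ and $\hat u_j$ is supported in $\{k\in[-\pi,\pi]^d:|k|\ge Rh\}$. So it remains to bound $I(k)$ for $|k|\ge\eta$.

The function $\eps(p)-\eps(p-k)$ has the form $|k|\sum_j(a_j\sin p_j+b_j\cos p_j)$, where $(a,b)$ lies in a compact set not containing $0$. No such sum vanishes identically on a surface $\{\eps=E\}$ with $|E|\le E_0$, if $E_0<|\mu|$ is small. Indeed, the reflections $p_j\mapsto-p_j$ would force $a=0$. Then $b=0$, because $(\cos p_j)_j$ fills an open part of a hyperplane that misses the origin.

By analyticity and compactness, at each point some tangential derivative of bounded order is uniformly non-zero. By van der Corput's sublevel estimate, the part of the surface on which $|\eps(p)-\eps(p-k)|\le2s$ has measure $\lesssim(s/|k|)^{c'}$ for some $c'\in(0,1]$. We separate the region where both $|\eps(p)|\le s$ and $|\eps(p-k)|\le s$, and obtain
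$$
I(k)\lesssim s^{-1}\ln(1/h)+\eta^{-2}s\,(s/|k|)^{c'}.
$$
The choice $s=\eta(|k|/\eta)^{c'/4}$ completes the proof.
\end{proof}

Consider the event
$$
\Xi_0=\big\{\|K^{-1/2}\lambda VK^{-1/2}\|\le M^{-1}\big\}\,.
$$
It is a convex set of potentials. We apply (T1) with $B_x=\lambda K^{-1/2}|\delta_x\rangle\langle\delta_x|K^{-1/2}$. Then
$$
\Big\|\sum B_x^2\Big\|\le\lambda^2\eta^{-1}\max_xK^{-1}(x,x)\lesssim M^{-3}\ln(1/h)\,.
$$
Hence $\Xi_0$ fails with probability at most $\frac12e^{-\sqrt M}$ for small $h$.

\begin{lemma}\label{apriori}
On $\Xi_0$, for low frequencies and all $\|\Delta\|_\infty\le\eta/4$, we have $\|\bK^{1/2}\cG\bK^{1/2}\|\prec1$. Consequently,
\begin{equation}\label{lp}
\|\cG\|_{\ell^1\to\ell^\infty}\prec1\,,\qquad\|\cG\|_{\ell^1\to\ell^2}\prec h^{-1/2},\qquad\|\cG\|_{\ell^1\to\ell^4}\prec h^{-1/8},
\end{equation}
and the same bounds hold for $\cG^*$.
\end{lemma}

\begin{proof}
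The operator $\bK^{-1/2}(\eta+iH_\Delta)\bK^{-1/2}$ differs from a unitary by at most $\frac14+M^{-1}\le\frac12$. So $\cG_1=(\eta+iH_\Delta)^{-1}$ satisfies $\|\bK^{1/2}\cG_1\bK^{1/2}\|\le2$. The identity $\cG=\cG_1+(\eta-\omega)\cG_1^2+(\eta-\omega)^2\cG_1\cG\cG_1$ then gives $\|\bK^{1/2}\cG\bK^{1/2}\|\le6+4\eta/\omega$. The bounds \eqref{lp} follow from Lemma \ref{free}.
\end{proof}

We can now choose $C_1$. Let $\|\psi\|_\infty\lesssim1$. For a test section $\phi$, the resolvent identity writes $\sum_x\overline\phi\,(f^h_\varpi[\psi]-f^h_\varpi[J\psi])$ as $T_c/(\pi\rho_F)$ times the trace of a product of four factors. These are two resolvents and two off-diagonal matrices, built from $\phi$ and from $\psi-J\psi$. By Lemmas \ref{free} and \ref{apriori}, the sum is $O_\prec((M^4/R)^c)\|\phi\|_{\ell^2}\|\psi\|_{\ell^2}$, with an exponent that does not depend on $C_1$. We fix $C_1$ so large that on $\Xi_0$, for low frequencies,
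\begin{equation}\label{high}
\|f^h_\varpi[\psi]-f^h_\varpi[J\psi]\|\le M^{-2}\|\psi\|\,.
\end{equation}

\subsection{Semi-classics}
Let $\mathfrak k=\fh_0\oplus(-\overline{\fh_0})$.

\begin{lemma}\label{semi}
There is an integer $k_0$, depending only on $d$, with the following property. Let $\bs$ and a real function $b$ have $C^{k_0}$ norms $O_\prec(1)$, and let $s_3\ge M^{-1}$. Then $\mathcal R=(T_c[\bs]+iT_cb\tau_3+i\mathfrak k)^{-1}$ satisfies
$$
\mathcal R(x,x)=\pi\rho_F\,\tau_3[\bQ[\bs](x)]\tau_3+ir\tau_3+O_\prec(h^{1/2})\,,
$$
where $r=O_\prec(1)$ is a real number.
\end{lemma}

\begin{proof}
We take $x=0$ and lift all objects to $\R^d$. For bounded $v\in\R^d$ and $E\in\R$ let
$$
\cD_v=[\bs]+ib\tau_3+\xi\tau_3\,v\cdot(\partial+iA\tau_3)\,,\qquad R_E=(\cD_v+iE\tau_3)^{-1},
$$
where $\partial$ is the ordinary gradient. Let $R^0_E=(1+iE\tau_3)^{-1}$.

On $L^2(\R^d)$ we have $\|R_E\|\le M$. The commutator of $\cD_v+iE\tau_3$ with $X_j$ is a constant matrix. Its commutator with $\partial_j$ is a multiplication operator of polynomial growth. Neither depends on $E$. By induction, first on the weights and then on the derivatives, $R_E$ is bounded on Schwartz space, with constants $O_\prec(1)$ that are uniform in $E$ and $v$. Only finitely many seminorms are needed below, and this fixes $k_0$. The identity
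$$
R_E=R_E^0+R_E(1-\cD_v)R_E^0
$$
improves the bound to $O_\prec((1+|E|)^{-1})$.

Fix $\zeta\in C_c^\infty(\{|X|<1\})$ with $\zeta(0)=1$, and put $w_{E,v}=R_E\zeta$ and $w^0_E=R_E^0\zeta$. These are matrix-valued functions. In the Schwartz seminorms,
\begin{equation}\label{w}
w\prec(1+|E|)^{-1},\qquad w-w^0\prec(1+|E|)^{-2},\qquad\partial_vw\prec(1+|E|)^{-2}.
\end{equation}
Our approximation to the column of $\mathcal R$ is
$$
u(Y)=\frac1{T_c}\int e^{ip\cdot Y/h}\,w_{\eps(p)/T_c,\,v(p)}(Y)\,\frac{dp}{(2\pi)^d}\,,\qquad Y\in h\Z^d.
$$
Taylor expansion of the hopping term gives
$$
\mathcal R^{-1}u=\delta_0+\int e^{ip\cdot Y/h}\varrho_p(Y)\,dp\,,\qquad\varrho_p\prec h\,(1+|\eps(p)|/T_c)^{-1},
$$
again in the Schwartz seminorms. We expand $(1+|Y|^2)^d\varrho_p(Y)$ in a Fourier integral in $Y$ and apply Plancherel's theorem in $p$. This shows that the error term has weighted $\ell^2$ norm $O_\prec(h\,T_c^{1/2})$.

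Now sum over the magnetic translations by $\Z^d$, and use $\|\mathcal R\|\prec h^{-1}$. We find that $\mathcal R(0,0)$ equals $u(0)$, plus the values $u(m)$ for $0\ne m\in\Z^d$ multiplied by unitary matrices, plus $O_\prec(h^{1/2})$.

For $m\neq0$ we have $w^0(m)=0$. By \eqref{w}, the region $|\eps|>E_0$ contributes $O_\prec(h|m|^{-d-1})$ to $u(m)$. On the remaining region we use the coarea formula and (T3) with $y=m/h$. Altogether $u(m)\prec h^{1/2}|m|^{-d-1}$, which is summable.

In $u(0)$, the part $w^0$ contributes
$$
\int(T_c+i\eps\tau_3)^{-1}\frac{dp}{(2\pi)^d}=\pi\rho_F+ir\tau_3+O_\prec(h)\,.
$$
In the part $w-w^0$ we can, by \eqref{w}, replace each level surface by the Fermi surface, at the cost of $O_\prec(h)$. This part is then $\rho_F\int\av{w_{E,v}(0)-w_E^0(0)}\,dE$.

On the line $y\mapsto y\xi v$, the terms $A$, $b$ and $E$ are removed by a gauge transformation. Hence $w_{E,v}(0)$ is the Fourier transform, at $E$, of a compactly supported and piecewise $C^1$ function of $y$. Its one-sided limits at $y=0$ are those of $\cD^{-1}(0,y)$. By Fourier inversion, $\int w_{E,v}(0)\,dE=\pi\mathsf g_v(0)$ as a principal value. Likewise $\int w^0_E(0)\,dE=\pi$. The claim now follows from Lemma \ref{line}.
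\end{proof}

\subsection{The local law}
Let
$$
\mathcal S=\{\phi:\ \|\phi\|_\infty\le M,\ \|\phi\|_{C^{k_0}}\le MR^{k_0+d}\}\,.
$$

\begin{proposition}\label{local}
For small $h$ there is an event $\Xi\subset\Xi_0$, of probability at least $1-e^{-\sqrt M}$, on which the following holds. For all $\phi\in\mathcal S$ and all low frequencies, the entries \eqref{block} of $\cG_{T_c\phi}$ satisfy
$$
\big\|(F,\re a)/(\pi\rho_F)-\bq[\phi]\big\|_\infty\le h^{1/16}.
$$
\end{proposition}

\begin{proof}
We first fix $\phi$ and $\omega$. Off $\Xi_0$ all quantities below are bounded by powers of $1/h$. The complement of $\Xi_0$ is therefore negligible in expectations.

\emph{Step 1. Concentration.} We have $\partial_{V_y}\cG(x,x)=-i\lambda\,\cG(x,y)\tau_3\cG(y,x)$. By \eqref{lp}, the squared length of this gradient on $\Xi_0$ is $O_\prec(\lambda^2h^{-1/2})=O_\prec(h^{1/2})$. Since $\Xi_0$ is convex, $\cG(x,x)$ is Lipschitz on it. We extend the real and imaginary parts of its entries to bounded Lipschitz functions of $V$ and apply (T2). With $m(x)=\EE\,\cG(x,x)$ this gives, for $s\ge h$,
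\begin{equation}\label{conc}
\mathbb P\big(\Xi_0\cap\{|\cG(x,x)-m(x)|>s\}\big)\lesssim\exp(-s^2h^{-1/2}M^{-C})\,.
\end{equation}

\emph{Step 2. Smoothness of the mean.} All estimates so far hold uniformly on the shifted lattices $X+\Lambda$. We use these lattices to define $m(X)$ for every $X\in\cC$.

Identify $X+Y+\Lambda$ with $X+\Lambda$ by parallel transport along $Y$. Since the law of the potential is translation invariant, we may use the same $V$ on both lattices. The hopping phases then change by the flux through the parallelogram spanned by a bond and $Y$. The section $\phi$ is replaced by its parallel translate. So the $Y$-derivatives of $H_{T_c\phi}$ of orders $1,\dots,k_0$ have norm $O_\prec(h)$.

We differentiate the resolvent, and estimate the two outer factors by \eqref{lp} and the inner ones by $1/\omega$. This gives $\|m\|_{C^{k_0}}\prec1$.

\emph{Step 3. The self-consistent equation.} Let $\mathbf m=\EE(F,\re a)/(\pi\rho_F)$, $\bs=(\phi,\varpi)+\nu\mathbf m$ and $b=\lambda^2\,\EE\im a/T_c$. Then Lemma \ref{semi} applies, and
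$$
\mathcal R^{-1}=\omega+iH_{T_c\phi}\big|_{V=0}+\lambda^2\tau_3m\tau_3\,.
$$
Gaussian integration by parts in the identity $(\omega+iH_{T_c\phi})\cG=1$ yields
$$
\EE\,\cG-\mathcal R=-\lambda^2\,\mathcal R\,\EE\big[\tau_3Z\tau_3\,\cG\big]\,,
$$
where $Z$ is multiplication by $\cG(y,y)-m(y)$. By \eqref{conc}, the moments of $\|Z\|$ are of size $O_\prec(h^{1/4})$. By Lemma \ref{semi}, $\|\mathcal R^*\delta_x\|^2_{\ell^2}\le|\mathcal R(x,x)|/\omega\prec h^{-1}$. Together with \eqref{lp}, this shows that $m(x)-\mathcal R(x,x)\prec h^{1/4}$. The same is true on every shifted lattice. Hence, on all of $\cC$,
$$
\mathbf m=\bQ[\bs]+O_\prec(h^{1/4})\,,\qquad\bs=\mathcal T\bs+O_\prec(h^{1/4})\,.
$$
Let $\bs^*$ be the exact solution of \eqref{eil}. Both $\bs$ and $\bs^*$ are $O_\prec(1)$ and have third component at least $M^{-1}$. So \eqref{contr2} gives
$$
\mathsf d(\bs,\bs^*)\le\big(1+O_\prec(h^{1/4})\big)(1-M^{-C})\,\mathsf d(\bs,\bs^*)+O_\prec(h^{1/4})\,.
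$$
Therefore $\mathsf d(\bs,\bs^*)\prec h^{1/4}$. By \eqref{contr}, $\mathbf m=\bq[\phi]+O_\prec(h^{1/4})$.

\emph{Step 4. Uniformity.} By \eqref{lp}, both $m(x)$ and, on $\Xi_0$, $\cG(x,x)$ are Lipschitz in $(\phi,\varpi)$ for the supremum norm, with constant $O_\prec(1)$. The set of these pairs has an $h^{1/12}$-net whose cardinality has logarithm $O_\prec(h^{-d/12})=O_\prec(h^{-1/4})$. For $s=h^{1/12}$, the right side of \eqref{conc} is $\exp(-h^{-1/3}M^{-C})$. A union bound over the net and over $x$ defines $\Xi$. On this event $\cG(x,x)-m(x)\prec h^{1/12}$ for all $x$, $\phi$ and $\omega$. By Step 2, $\mathbf m$ varies by $O_\prec(h)$ on each lattice cube. This completes the proof.
\end{proof}

By the Borel--Cantelli lemma, almost surely $\Xi$ occurs for all small $h$. \emph{For the rest of the paper we fix potentials in $\Xi$}, and all arguments are deterministic.

Let $\rho(\omega)=\int\omega(\omega^2+\eps^2)^{-1}dp/(2\pi)^d$. Then $\rho(\omega)=\pi\rho_F+O(\omega)$ and $\rho(\omega)\le1/\omega$.

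\begin{lemma}\label{normal}
For small $h$, all $x$ and all $\omega\ge T_c/M$,
$$
|\re G(x,x)-\rho(\omega)|\le M^{-1/2}(1+\omega)^{-1}.
$$
Consequently $w_\varpi\to1/\varpi$ and $W_t\to\ln t$, uniformly in $x$ and locally uniformly in $\varpi,t>0$.
\end{lemma}

\begin{proof}
For low frequencies, use Proposition \ref{local} with $\phi=0$, for which $\bq=(0,1)$.

For $\omega\ge\eta$ let $G_0=(\omega+i\fh_0)^{-1}$. Then $|G_0|\le K^{-1}$ and $|G_0|(x,x)\lesssim\ln(1/h)/(1+\omega)$. On $\Xi_0$, a Neumann series gives $|G(x,x)-G_0(x,x)|\le2M^{-1}|G_0|(x,x)$. To compare $G_0$ with $G_*=(\omega+i\eps)^{-1}$, let $\chi$ be a smooth cut-off to a small ball, with $\chi(x)=1$. In the local gauge,
$$
\chi G_0\delta_x-G_*\delta_x=iG_*(\eps\chi-\chi\fh_0)G_0\delta_x\,.
$$
The value of this function at $x$ is $\lesssim(h/\omega)\ln(1/h)/(1+\omega)$. This proves the bound.

Its contribution to $2T\sum_n\re G(x,x)/\omega_n$ is $O(M^{-1/2}\ln(1/h))=o(1)$. The statement about $W_t$ therefore follows from the asymptotics of the integral in \eqref{Tc}.
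\end{proof}

The next proposition extends the local law to all bounded order parameters. Its error is \emph{relative} to the size of $\psi$. This is what will allow us to show that the normal state is exactly, and not only approximately, the minimizer.

\begin{proposition}\label{rough}
Let $\|\psi\|_\infty\le C_0$, and let $\varpi$ lie in a compact subset of $(0,\infty)$. Then, for small $h$,
$$
\|f^h_\varpi[\psi]-q_\perp[J\psi]\|\le M^{-1}\|\psi\|\,.
$$
\end{proposition}

\begin{proof}
By \eqref{J}, $\phi=J\psi$ belongs to $\mathcal S$. By \eqref{high} it suffices to show that $f^h_\varpi[\phi]-q_\perp[\phi]\prec h^{1/32}\|\psi\|$. If $\|\psi\|\ge h^{1/32}$, this follows from Proposition \ref{local}.

If $0<\|\psi\|<h^{1/32}$, let $\beta=h^{1/32}/\|\psi\|$. By \eqref{J}, $\beta\phi\in\mathcal S$ and $\|\phi\|_\infty\prec\|\psi\|$. By \eqref{cubic} and \eqref{lin}, each of the maps $\Phi=f^h_\varpi$ and $\Phi=q_\perp$ is linear up to a cubic error. Hence
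$$
\Phi[\phi]-\beta^{-1}\Phi[\beta\phi]\prec\beta^2\|\phi\|_\infty^3\prec h^{1/16}\|\psi\|\,.
$$
Proposition \ref{local}, applied to $\beta\phi$, bounds the remaining difference by $\beta^{-1}h^{1/16}=h^{1/32}\|\psi\|$.
\end{proof}

In view of \eqref{J}, \emph{Proposition \ref{limit} thus holds for sections $\psi_h$ on $\Lambda$, with $f^h_{\varpi_h}[\psi_h]$ in place of $q_\perp$.} In particular, suppose that $\psi_h\to\psi$ in $L^2$ with uniformly bounded supremum norms, and that $\varpi_h\to\varpi$. Then
\begin{equation}\label{term}
\Theta^h_{\varpi_h}(\psi_h)\to\Theta_\varpi(\psi)\,.
\end{equation}
This also shows that $\Theta_\varpi\ge0$.

\section{A priori bounds on minimizers}

In this section and the next we let $t_h\to t>0$. We write $\Theta^h_n$ for $\Theta^h_\varpi$ at $\varpi=\pi t_h(2n+1)$.

\begin{lemma}\label{sup}
The minimizers $\psi_h$ of $P_{h,t_h}$ are bounded in $L^\infty$.
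\end{lemma}

\begin{proof}
Let $\Delta=T_c\psi_h$ and $\Delta_*=\|\Delta\|_\infty$. Then $\Delta_*\le g$, and we may assume that $\Delta_*\ge T$. We indicate the frequency in $F$ by a subscript and split the sum in \eqref{gap} at $2\Delta_*$.

For $\omega\ge2\Delta_*$, \eqref{cubic} and the Schwarz inequality give
$$
|F_\omega(x)|\le\Delta_*\,\frac{\re G(x,x)}\omega\Big(1+\frac{2\Delta_*^2}{\omega^2}\Big)\,.
$$
By Lemma \ref{normal}, these frequencies contribute at most $\Delta_*(\rho_F\ln(1/\Delta_*)+C)$ to $2T\sum_n|F_{\omega_n}|$. In particular, $|F_{2\Delta_*}|\lesssim1$.

By \eqref{block}, $F_\omega(x)$ is the off-diagonal entry of $H_\Delta(\omega^2+H_\Delta^2)^{-1}$ at $(x,x)$. So $2T\sum_{\omega_n<2\Delta_*}(F_{\omega_n}-F_{2\Delta_*})$ is the corresponding entry of a function $\beta(H_\Delta)$, where
$$
|\beta(E)|\le2T\sum_n\frac{|E|}{\omega_n^2+E^2}\cdot\frac{4\Delta_*^2}{4\Delta_*^2+E^2}\le\frac{2\Delta_*^2}{4\Delta_*^2+E^2}\,.
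$$
The resolvent identity and Lemma \ref{normal} give, for $\omega\ge T_c/M$,
\begin{equation}\label{dos}
\|\cG_\Delta\|^2_{\ell^1\to\ell^2}\le(1+\|\Delta\|_\infty/\omega)^2\,\|\cG_0\|^2_{\ell^1\to\ell^2}\lesssim(1+\|\Delta\|_\infty/\omega)^2/\omega\,.
\end{equation}
Taking $\omega=2\Delta_*$, we see that the entry of $\beta(H_\Delta)$ is $O(\Delta_*)$. There are $O(\Delta_*/T)$ frequencies below $2\Delta_*$, so their total contribution is $O(\Delta_*)$.

At a point where $|\Delta|=\Delta_*$, the gap equation now gives $1/g\le\rho_F\ln(1/\Delta_*)+C$. By \eqref{Tc}, this means that $\Delta_*\lesssim T_c$.
\end{proof}

\begin{lemma}\label{comp}
The minimizers $\psi_h$ of $P_{h,t_h}$ are precompact in $L^2$.
\end{lemma}

\begin{proof}
We may assume that $\sigma_h=\|\psi_h\|>0$ and that $\psi_h/\sigma_h\rightharpoonup\phi$. Fix $n$ and $s\in(0,1]$. By Proposition \ref{limit}(a), the sequence $f^h[s\psi_h]/\sigma_h$ at the $n$-th frequency is precompact. By Lemma \ref{diss}, Proposition \ref{rough} and \eqref{J}, its norm is at most $s(\varpi_n^{-1}+C\varpi_n^{-3})+o(1)$. Therefore
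$$
\liminf_{h\to0}\frac{\Theta^h_n(\psi_h)}{\sigma_h^2}\ge\frac{1-\|\phi\|}{\varpi_n}-\frac C{\varpi_n^3}\,.
$$
On the other hand, $P_{h,t_h}(\psi_h)\le0$. By Lemmas \ref{key} and \ref{normal}, the terms $\Theta^h_n(\psi_h)/\sigma_h^2$ are non-negative and have a bounded sum. Since $\sum_n1/\varpi_n=\infty$, it follows that $\|\phi\|=1$. So the convergence is strong.
\end{proof}

\section{Proof of Theorem \ref{energy}}

\subsection{Lower bound}
Let $\psi$ be a limit point of minimizers. By \eqref{P}, Lemma \ref{normal}, \eqref{term} and Fatou's lemma, along the corresponding subsequence,
\begin{equation}\label{liminf}
\liminf\,\min P_{h,t_h}\ge\cE_t(\psi)\,.
\end{equation}

\subsection{Upper bound}
We claim that, for every smooth $\psi$,
\begin{equation}\label{limsup}
P_{h,t_h}(\psi)\to\cE_t(\psi)\,.
\end{equation}
In view of \eqref{term}, we only need to control the tail of the sum. Constants may now depend on $\psi$. For $\max\{1,2\|\psi\|_\infty\}\le\varpi\le M$, Proposition \ref{local} and \eqref{tailE} give $\Theta^h_\varpi(\psi)\lesssim\varpi^{-3/2}+h^{1/16}$. The second term sums to $O(Mh^{1/16})=o(1)$.

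For $\varpi>M$ we use \eqref{cubic} and expand a square. With $\Delta=T_c\psi$,
$$
\Theta^h_\varpi(\psi)=\frac{h^d}{2\pi\rho_FT_c}\,\big\|G\Delta-\Delta\overline G^{\,*}\big\|_\HS^2+O(\varpi^{-3})\,.
$$
We have $G\Delta-\Delta\overline G^{\,*}=iG(\Delta\overline{\fh_0}-\fh_0\Delta)\overline G^{\,*}$, since the random potential cancels. The middle factor has norm $\lesssim hT_c$, and $\|G\|_\HS^2\lesssim h^{-d}/\omega$. Hence $\Theta^h_\varpi(\psi)\lesssim(1+\xi^2)\varpi^{-3}$. The sum over these frequencies is $O(M^{-1})$. This proves \eqref{limsup}.

\subsection{Approximation by smooth order parameters}
It remains to show that the infimum of $\cE_t$ over smooth sections equals its infimum over $L^\infty$. Let $\psi$ be bounded, with $\cE_t(\psi)<\infty$. On bounded subsets of $L^\infty$, each $\Theta_\varpi$ is $L^2$-continuous, and for large $\varpi$
$$
\Theta_\varpi=\mathcal Q_\varpi+O(\varpi^{-2})
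$$
with a non-negative quadratic form $\mathcal Q_\varpi$, which we now identify. By dominated convergence, it then suffices to find smooth and uniformly bounded $\psi_k\to\psi$ with $\mathcal Q_\varpi(\psi_k)\lesssim\mathcal Q_\varpi(\psi)+\varpi^{-2}$.

In regime (D) we use \eqref{trial} with $z=(\varpi+\frac D2\Pi^2)^{-1}\psi$, together with the reverse inequality. The diamagnetic inequality gives $\|z\|_\infty\le\|\psi\|_\infty/\varpi$. We obtain
$$
\mathcal Q_\varpi(\psi)=\big(\psi,[\varpi^{-1}-(\varpi+\tfrac D2\Pi^2)^{-1}]\psi\big)\,.
$$
So $\psi_k=e^{-\Pi^2/k}\psi$ has the required properties.

In regime (K), \eqref{lin} gives $q_\perp[\psi]=\av{(\varpi+\frac\xi2\nabla_v)^{-1}}\psi+O(\varpi^{-2})$. Hence
$$
\mathcal Q_\varpi(\psi)=\int_0^\infty e^{-2\varpi y}\,\|\psi-e^{-y\xi\nabla_v}\psi\|^2\,dy\,.
$$
Let $\psi_k$ be obtained by mollifying each $\chi_j^4\psi$ in its local gauge. Mollification is a contraction and commutes with translations. For small $y$, translations agree with parallel transport, and commute with $\chi_j^4$, up to $O(y)$. Therefore
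$$
\|\psi_k-e^{-y\xi\nabla_v}\psi_k\|\lesssim\|\psi-e^{-y\xi\nabla_v}\psi\|+y\|\psi\|\,,
$$
which gives the required bound.

Together with \eqref{liminf}, \eqref{limsup} and Lemmas \ref{sup} and \ref{comp}, this proves Theorem \ref{energy}.\qed

\section{Proof of Theorem \ref{main}}

We work in regime (D) and put $a=DE_A$.

\subsection{Lower bound on $\underline{T_c(h)}$}
We may assume that $t_c(a)>0$. Fix $0<t_1<t_c(a)$, and choose $a'>a$ with $\mathfrak f(t_1,a')<0$. Let $\phi_0$ be a normalized ground state of $\Pi^2$, and let $\psi=\beta\phi_0$ with a small $\beta>0$. We apply \eqref{trial} with $z=\psi/(\varpi+a'/2)$ and obtain
$$
2\min\mathcal U_{\varpi,\psi}\le-\frac{\beta^2}{\varpi+a'/2}+\frac{C\beta^4}{(\varpi+a'/2)^3}\,.
$$
The sum $2\pi t\sum_n(\varpi_n+a'/2)^{-3}$ is bounded uniformly in $t$. For sufficiently small $\beta$, therefore,
$$
\cE_t(\psi)\le\beta^2\,\mathfrak f(t_1,a')+C\beta^4=:-2c<0\qquad\text{for all }0<t\le t_1\,.
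$$
Fix $0<t_0<t_1$. By \eqref{limsup}, $P_{h,t}(\psi)\le-c$ for all $t\in[t_0,t_1]$, once $h$ is small.

To reach $T=0$, write
$$
\mathcal P_T(\Delta)=\mathcal P_0(\Delta)-Z_T(H_\Delta)+Z_T(H_0)\,,\qquad Z_T(H)=T\Tr\ln(1+e^{-|H|/T})\,.
$$
The quantity $Z_T(H)$ is non-negative and increasing in $T$. With $T_0=t_0T_c$ and $T\le T_0$, it follows that $\mathcal P_T(\Delta)\le\mathcal P_{T_0}(\Delta)+Z_{T_0}(H_\Delta)$. By \eqref{dos} with $\omega=T_c$,
$$
Z_{T_0}(H_\Delta)\lesssim T_0T_c^2\Tr(T_c^2+H_\Delta^2)^{-1}\lesssim t_0T_c^2h^{-d}.
$$
Thus $P_{h,t}(\psi)\le-c+Ct_0$ for $0\le t\le t_0$. This is negative if $t_0$ is chosen small. Hence $\underline{T_c(h)}\ge t_1T_c$ for all small $h$.

\subsection{Upper bound on $\overline{T_c(h)}$}
Fix $t_2\in(t_c(a),2)$. We show that, for small $h$, $\psi=0$ is the only minimizer of $P_{h,t}$ for every $t\ge t_2$. For $t\ge2$ this follows from Lemmas \ref{key} and \ref{normal}, since $W_t\ge W_2>0$.

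If the claim failed, there would be a sequence $h\to0$, temperatures $t_h\to t\in[t_2,2]$, and minimizers $\psi_h\ne0$. These are bounded in $L^\infty$ by Lemma \ref{sup}. We apply Propositions \ref{limit}(c) and \ref{rough} to $s\psi_h$ and integrate over $s$. For every $n$, this gives
$$
\liminf_{h\to0}\frac{\Theta^h_n(\psi_h)}{\|\psi_h\|^2}\ge\frac1{\varpi_n}-\frac1{\varpi_n+a/2}\,.
$$
All terms of the sum in \eqref{P} are non-negative. By Fatou's lemma and Lemma \ref{normal},
$$
0\ge\liminf_{h\to0}\frac{P_{h,t_h}(\psi_h)}{\|\psi_h\|^2}\ge\mathfrak f(t,a)>0\,.
$$
This is a contradiction. Hence $\overline{T_c(h)}\le t_2T_c$ for all small $h$. Since $\underline{T_c(h)}\le\overline{T_c(h)}$, and since $t_1$ and $t_2$ can be taken arbitrarily close to $t_c(a)$, Theorem \ref{main} follows.\qed

\end{document}
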